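\documentclass[11pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newcommand{\GG}{\underline{G}}
\newcommand{\BB}{\underline{B}}
\newcommand{\GS}{\underline{\widetilde{G}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Convolutions of Harish-Chandra characters]{Convolutions of Harish-Chandra characters and multiplicities of $K$-types}
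\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a local field of characteristic $0$. Characters of $G$ are locally in $L^{1+\epsilon}$, but the best general $\epsilon$ tends to $0$ as the rank grows. We show that their behavior under convolution does not degenerate in this way: the convolution of any three compactly truncated Harish-Chandra characters is continuous. Two factors do not suffice.

For $p$-adic $G$ it follows that all but finitely many $K$-types $\tau$ of an irreducible representation occur with multiplicity less than $(\dim\tau)^{1/3}$, whatever the group and the residue characteristic. The exponent obtained by Glazer, Gordon and Hendel tends to $1$ with the rank. We also show that $1/3$ cannot be replaced by any number below $(5-\sqrt{17})/4=0.219\ldots$. Finally, we prove that the variety of framed local systems on a punctured surface of negative Euler characteristic has rational singularities, for every connected reductive group.
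\end{abstract}

\maketitle

\section{Introduction}

Let $\GG$ be a connected reductive group over a local field $F$ of characteristic $0$, and put $G=\GG(F)$. We write $\mathrm{Rep}(G)$ for the admissible representations of $G$ of finite length (smooth, and Fr\'echet of moderate growth when $F$ is Archimedean). Harish-Chandra proved that the character of $\pi\in\mathrm{Rep}(G)$ is represented by a locally integrable function $\theta_\pi$.

Glazer, Gordon and Hendel \cite{GGH} measured the singularities of $\theta_\pi$ by
\[
\epsilon_\star(\pi)=\sup\{\epsilon:\theta_\pi\in L^{1+\epsilon}_{\mathrm{loc}}(G)\}.
\]
They proved that $\epsilon_\star(\pi)\geq 2/h$, where $h$ is the largest Coxeter number of a simple factor of $\GG_{\overline F}$, and that equality holds for generic representations of $p$-adic $\GL_n$. Tsai \cite{Tsa} gave further lower bounds. On the Lebesgue scale, then, characters in large rank are barely better than integrable, and the estimates derived from $\epsilon_\star$ deteriorate accordingly. For example, Young's inequality needs more than $1+h/2$ factors to make a convolution of characters bounded.

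\begin{question}\label{q:main}
Do characters have a regularity property which is uniform in the group? Specifically:
\begin{enumerate}
\item How many characters must be convolved to produce a continuous function?
\item For $p$-adic $G$ and a compact open subgroup $K$, how large can the Fourier coefficients of $\theta_\pi|_K$ be?
\end{enumerate}
\end{question}

We answer the first part exactly, and confine the answer to the second to a short interval of exponents.

\subsection{Multiplicities of $K$-types}

Suppose that $F$ is non-Archimedean and $K\leq G$ is compact and open. For $\tau\in\Irr(K)$ put
\[
d_\tau=\dim\tau,\qquad m(\tau,\pi)=\dim\Hom_K(\tau,\pi).
\]
The numbers $m(\tau,\pi)$ are the Fourier coefficients in Question \ref{q:main}(2). We define the \emph{multiplicity exponent}
\[
\kappa(\pi)=\inf\Big\{c\geq0:\ \sup_{\tau\in\Irr(K)} m(\tau,\pi)\,d_\tau^{-c}<\infty\Big\}.
\]
It does not depend on $K$ (Lemma \ref{lem:indep}). Local integrability gives $\kappa(\pi)\leq1$. Theorems B and E of \cite{GGH}, the latter proved with the Hausdorff--Young inequality, improve this to
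\begin{equation}\label{eq:GGH}
\kappa(\pi)\leq\frac{h-2}{h+2}.
\end{equation}

Explicit branching laws are scarce, even for the unramified principal series of $\GL_n(F)$. The case $n=3$ was treated by Campbell--Nevins \cite{CN} and completed by Onn--Singla \cite{OS}. For general $n$, see Onn--Prasad--Vaserstein \cite{OPV} on the relevant double cosets, and Dagar \cite{Dag} on the multiplicity of a particular constituent. We know of no bound for $\kappa$ in the literature which stays away from $1$ as the rank grows.

\subsection{Main results}

\begin{theorem}\label{A}
Let $F$ be any local field of characteristic $0$. Let $\pi_1,\pi_2,\pi_3\in\mathrm{Rep}(G)$ and $\phi_1,\phi_2,\phi_3\in C_c(G)$. Then the integral defining
\[
(\phi_1\theta_{\pi_1})*(\phi_2\theta_{\pi_2})*(\phi_3\theta_{\pi_3})
\]
converges absolutely at every point of $G$, and is a continuous function.
\end{theorem}

The next theorem translates this to $K$-types. Its second part shows that, in the $p$-adic case, three is the exact number of factors for every infinite-dimensional representation.

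\begin{theorem}\label{B}
Let $F$ be non-Archimedean of characteristic $0$, let $\pi\in\mathrm{Rep}(G)$, and let $K\leq G$ be a compact open subgroup.
\begin{enumerate}
\item We have
\[
\sum_{\tau\in\Irr(K)}\frac{m(\tau,\pi)^3}{d_\tau}<\infty .
\]
In particular $m(\tau,\pi)<d_\tau^{1/3}$ for all but finitely many $\tau$, and $\kappa(\pi)\leq\frac13$.
\item If $\dim\pi=\infty$, then $(1_K\theta_\pi)*(1_K\theta_\pi)$ is not essentially bounded.
\end{enumerate}
\end{theorem}

This is stronger than (\ref{eq:GGH}) as soon as $h\geq4$. A power of the dimension cannot be avoided, and the exponent cannot be lowered by much.

\begin{theorem}\label{C}
Let $F$ be non-Archimedean of characteristic $0$, and let $\pi$ be an irreducible generic representation of $\GL_n(F)$. If $n=2a+b$ with $a,b\geq1$, then
\begin{equation}\label{eq:lower}
\kappa(\pi)\geq\frac{(a-1)(b-1)+\binom a2}{3a^2+3ab+\binom a2+\binom b2}.
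\end{equation}
Consequently $\kappa(\pi)>0$ for $n\geq5$, and, with an absolute implied constant,
\[
\frac{5-\sqrt{17}}{4}-O\Big(\frac1n\Big)\leq\kappa(\pi)\leq\frac13 .
\]
\end{theorem}

Theorem \ref{A} rests on a geometric fact about the Weyl discriminant $D$ of $\GG$. We write $\lct(f)$ for the minimum of the log-canonical thresholds of a regular function $f$ over all geometric points.

\begin{theorem}\label{D}
Let $\GG$ be a connected reductive group over a field $k$ of characteristic $0$, and let $g\in\GG(k)$. Then the function
\[
f_g(x,y)=D(x)\,D(y)\,D(y^{-1}x^{-1}g)
\]
on $\GG\times\GG$ satisfies $\lct(f_g)>\frac12$.
\end{theorem}

We turn to some complements and applications.

\subsubsection{Zeta functions and convolution squares}

Kionke and Klopsch \cite{KK} attach to $\pi|_K$ a Dirichlet series which, up to a shift of the variable, is $\sum_\tau m(\tau,\pi)d_\tau^{-s}$.

\begin{cor}\label{cor:zeta}
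In the setting of Theorem \ref{B}, the series $\sum_\tau m(\tau,\pi)d_\tau^{-s}$ converges for $s\geq1$, and $(1_K\theta_\pi)*(1_K\theta_\pi)\in L^3(K)$.
\end{cor}

Thus the integrability exponent, which may be as small as $2/h$, is at least $2$ after one self-convolution.

\subsubsection{Principal series in arbitrary characteristic}

For principal series of split groups the bound is uniform in the representation, and the characteristic plays no role.

\begin{prop}\label{prop:ps}
Let $F$ be any non-Archimedean local field, with ring of integers $\cO$. Let $\GG$ be a split connected reductive group over $\cO$, and $K=\GG(\cO)$. There is a constant $S=S(\GG,F)$ such that
\[
\sum_{\tau\in\Irr(K)} \frac{m(\tau,\pi)^3}{d_\tau}\leq S
\]
whenever $\pi$ is a subquotient of a representation induced from a smooth character of a Borel subgroup.
\end{prop}

\subsubsection{Framed local systems}

Let $\GS$ be the Grothendieck--Springer variety of pairs $(z,\BB')$, where $\BB'$ is a Borel subgroup and $z\in\BB'$. For $\gamma\geq0$ and $k\geq1$ define
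\[
\Phi_{\gamma,k}:\GG^{2\gamma}\times\GS^{k}\to\GG,\qquad
\big((x_i,y_i)_i,(z_j,\BB_j)_j\big)\mapsto\prod_{i=1}^{\gamma}[x_i,y_i]\prod_{j=1}^kz_j .
\]
Modulo conjugation, $\Phi_{\gamma,k}^{-1}(1)$ parametrizes the framed local systems of Fock and Goncharov \cite{FG} on a surface of genus $\gamma$ with $k$ punctures. A morphism is called \emph{(FRS)} if it is flat and its geometric fibers are reduced with rational singularities.

\begin{theorem}\label{E}
Let $\GG$ be a complex connected reductive group which is not a torus, and let $k\geq1$. Then $\Phi_{\gamma,k}$ is (FRS) if and only if $2\gamma-2+k>0$.
\end{theorem}

Closed surfaces were studied by Aizenbud--Avni \cite{AA}, Budur \cite{Bud} and Herbig--Schwarz--Seaton \cite{HSS}. Glazer and Hendel \cite{GH} proved in general that sufficiently many self-convolutions of a dominant morphism to an algebraic group are (FRS). The case $\gamma=0$ says that for $\GS\to\GG$ the number needed is exactly three.

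\subsection{Main ideas of the proofs and an open question}

\subsubsection{The upper bounds}

In \cite{GGH}, information flows from singularities to multiplicities. We begin by going the other way.

\begin{itemize}
\item \textbf{Step 1: an inequality for compact groups.} For a closed subgroup $H\leq K$, we bound $\sum_\tau(\dim\tau^H)^3/d_\tau$ by $(\sum_\omega p_\omega^{1/2})^2$, where the $p_\omega$ are the masses of the double cosets of $H$ (Proposition \ref{prop:cosets}).
\item \textbf{Step 2: the flag variety.} When $H$ is a Borel subgroup of $\GG(\cO)$, the sum $\sum_\omega p_\omega^{1/2}$ can be estimated without classifying the double cosets. It is dominated by the Gindikin--Karpelevich integral at the edge of its domain of convergence, and the action of the compact torus supplies a small additional saving. This proves Proposition \ref{prop:ps}.
\item \textbf{Step 3: passing to geometry.} Step 2 bounds the integral of $|f_g|^{-1/2}$ only over split elements of a split group. Since it holds for every $\Qp$, it can be tested along each divisor of a suitable alteration. This gives Theorem \ref{D}.
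\item \textbf{Step 4: returning to analysis.} Theorem \ref{D} is insensitive to the field and to the form of the group. With Harish-Chandra's estimate $|\theta_\pi|\ll|D|^{-1/2}$ it gives Theorem \ref{A}. Theorem \ref{B} follows because multiplicities are non-negative.
\end{itemize}

The idea of moving between $p$-adic representation theory and rational singularities in both directions is due to Aizenbud and Avni \cite{AA}, and Steps 3 and 4 follow their example.

\subsubsection{The lower bound}

For Theorem \ref{C} we use a subgroup of $\GL_n(\cO)$ which contains a Borel subgroup and maps onto a three-block parabolic subgroup over $\cO/\varpi^s$. The image of the Borel subgroup is small, so it fixes many vectors in a large irreducible representation of the parabolic subgroup.

We do not determine the optimal exponent.

\begin{question}
What is the supremum of $\kappa(\pi)$ over all $p$-adic reductive groups and all $\pi$? By Theorems \ref{B} and \ref{C} it lies in $[\frac{5-\sqrt{17}}4,\frac13]$.
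\end{question}

\subsection{Conventions}
\begin{itemize}
\item Algebraic groups are underlined, and their groups of $F$-points are not.
\item $|\cdot|$ is the normalized absolute value of $F$. In the non-Archimedean case, $\cO$ is the ring of integers, $\varpi$ is a uniformizer and $q=\#\cO/\varpi$.
\item Compact groups carry their Haar probability measure, and $\chi_\tau$ is the character of $\tau$. Thus $\chi_\tau*\chi_\tau=d_\tau^{-1}\chi_\tau$, and $\chi_\tau*\chi_{\tau'}=0$ for inequivalent irreducible $\tau,\tau'$.
\end{itemize}

\section{Preliminaries}

\subsection{Characters and $K$-types}

The Weyl discriminant $D(g)$ is the coefficient of $s^r$ in $\det(s+1-\Ad(g))$, where $r$ is the absolute rank of $\GG$.

\begin{thm}[{Harish-Chandra \cite{HC65}, \cite[Theorem 16.3]{HC99}}]\label{thm:HC}
For $\pi\in\mathrm{Rep}(G)$, the function $\theta_\pi$ is continuous on $\{D\neq0\}$, and $|D|^{1/2}\theta_\pi$ is locally bounded on $G$.
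\end{thm}

We set $\theta_\pi=0$ on $\{D=0\}$.

\begin{lem}\label{lem:indep}
The exponent $\kappa(\pi)$ does not depend on $K$.
\end{lem}

\begin{proof}
It suffices to compare $K$ with an open subgroup $K'$, of index $i$ say. If $\tau'\in\Irr(K')$ occurs in $\tau\in\Irr(K)$, then $d_{\tau'}\leq d_\tau\leq i\,d_{\tau'}$ and $m(\tau,\pi)\leq m(\tau',\pi)$. Conversely, $\Ind_{K'}^K\tau'$ has length at most $i$. By Frobenius reciprocity, one of its constituents $\tau$ satisfies $m(\tau',\pi)\leq i\,m(\tau,\pi)$.
\end{proof}

\subsection{Rational singularities and pushforwards of measures}

\begin{thm}\label{thm:AA}
Let $\Psi:X\to Y$ be a morphism of smooth irreducible varieties over a field $k$ of characteristic $0$.
\begin{enumerate}
\item \textup{(Elkik \cite{Elk})} The set of points at which $\Psi$ is (FRS) is Zariski open.
\item \textup{(\cite[Theorem 3.4]{AA}; Reiser \cite{Rei} for $\R$)} Let $k$ be $\R$ or a non-Archimedean local field. If $\Psi$ is (FRS), then the pushforward of a smooth compactly supported measure on $X(k)$ has continuous density.
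\item \textup{(\cite[Theorem 3.4]{AA})} Let $k$ be finitely generated and $x\in X(k)$. Suppose that each finite extension of $k$ embeds in a non-Archimedean local field $F$ with the following property: some non-negative smooth compactly supported measure on $X(F)$, not vanishing at $x$, has a pushforward with continuous density. Then $\Psi$ is (FRS) at $x$.
\end{enumerate}
\end{thm}

Reiser's theorem is used only for the Archimedean case of Theorem \ref{A}.

\begin{thm}[Cassels \cite{Cas}]\label{thm:Cassels}
Given a finitely generated field of characteristic $0$ and finitely many of its elements, there are a prime $p$ and an embedding of the field in $\Qp$ which sends these elements into $\Zp$.
\end{thm}

We also use four facts about the minimal exponent $\widetilde\alpha_x(f)$ of a regular function at a zero $x$; see \cite[\S6]{MP}.
\begin{itemize}
\item One has $\min(1,\widetilde\alpha_x(f))=\lct_x(f)$.
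\item A reduced hypersurface $\{f=0\}$ has rational singularities at $x$ if and only if $\widetilde\alpha_x(f)>1$ \cite{Sai93}.
\item For $l\geq2$, the polynomial $P=w_1^l+\dots+w_k^l$ has $\widetilde\alpha_0(P)=k/l$.
\item For this $P$, one has $\widetilde\alpha_{(x,0)}(f+P)=\widetilde\alpha_x(f)+k/l$, where $f$ and $P$ are in separate variables \cite{Sai94}.
\end{itemize}

\subsection{Singular integrals in families}

Over $\C$, the next lemma is part of the semicontinuity theorem of Demailly and Koll\'ar \cite{DK}. We need it over the other local fields.

\begin{lem}\label{lem:stable}
Let $F$ be $\R$ or a non-Archimedean local field of characteristic $0$. Let $X,Y$ be smooth geometrically irreducible $F$-varieties, let $f$ be a regular function on $X\times Y$, and put $f_s=f(\cdot,s)$. Let $s_0\in Y(F)$, and let $c\in(\frac12,1)$ be a rational number with $c<\lct(f_{s_0})$. Then for every compact $\Omega\subseteq X(F)$ and every smooth positive measure $dx$, the integral
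\[
\int_\Omega|f_s(x)|^{-c}\,dx
\]
is bounded for $s$ in a neighborhood of $s_0$.
\end{lem}

\begin{proof}
Write $c=1-k/l$ with $2\leq k<l$, and let $P(w)=w_1^l+\dots+w_k^l$. For $u\in F^\times$ consider
\[
\Psi:X\times\mathbb A^k\times Y\to\mathbb A^1\times Y,\qquad \Psi(x,w,s)=(P(w)-uf_s(x),\,s).
\]
All its fibers are hypersurfaces in $X\times\mathbb A^k$, so it is flat. The fiber over $(0,s_0)$ is smooth away from $\{w=0,\ f_{s_0}=0\}$, and in particular reduced. At a point of this locus its minimal exponent is at least $k/l+\lct(f_{s_0})>1$. Hence this fiber has rational singularities, and $\Psi$ is (FRS) on a Zariski open set $V$ containing it.

Choose non-negative smooth compactly supported functions $\phi$ on $X(F)$ and $\phi'$ on $F^k$, equal to $1$ on $\Omega$ and on a large ball respectively. Let $\rho$ be the density of $P_*(\phi'\,dw)$. It is continuous on $F^\times$. We set $\rho(0)=0$, which makes it lower semicontinuous. The measure $\Psi_*(\phi\phi'\,dx\,dw\,ds)$ has density
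\[
J(z,s)=\int\phi(x)\,\rho(z+uf_s(x))\,dx .
\]
By compactness, the part of the support of $\phi\phi'$ lying over a small neighborhood of $(0,s_0)$ is contained in $V(F)$. So by Theorem \ref{thm:AA}(2), $J$ is essentially bounded near $(0,s_0)$. By Fatou's lemma $J$ is lower semicontinuous, and hence it is bounded there. In particular $J(0,s)$ is bounded for $s$ near $s_0$.

Let $0\leq\phi_0\leq1$ be a smooth bump function at $(1,0,\dots,0)\in F^k$, and let $\rho_0$ be the density of $P_*(\phi_0\,dw)$, so that $\rho_0(1)>0$. For $t\neq0$ in any prescribed bounded set, we have $\phi'(w)\geq\phi_0(w/t)$ provided the ball was chosen large enough. Rescaling gives
\[
\rho(t^l)\geq|t|^{k-l}\rho_0(1)=|t^l|^{-c}\rho_0(1).
\]
Thus a constant multiple of $J(0,s)$ bounds the integral of $|f_s|^{-c}$ over those $x\in\Omega$ for which $uf_s(x)$ is a non-zero $l$-th power. It remains to sum over representatives $u$ of the finite group $F^\times/F^{\times l}$, and to note that $\{f_s=0\}$ is a null set for $s$ near $s_0$.
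\end{proof}

\section{Multiplicities and the masses of double cosets}\label{sec:cosets}

\subsection{An inequality for profinite groups}

\begin{prop}\label{prop:cosets}
Let $K$ be a profinite group and $H$ a closed subgroup. Let $\{\omega\}$ be a family of distinct open double cosets of $H$ whose union has measure $1$, and let $p_\omega$ be the measure of $\omega$. Then
\[
\sum_{\tau\in\Irr(K)}\frac{(\dim\tau^H)^3}{d_\tau}\leq\sum_{\omega,\omega'}\min(p_\omega,p_{\omega'})\leq\Big(\sum_\omega p_\omega^{1/2}\Big)^2 .
\]
\end{prop}

\begin{proof}
Put $m_\tau=\dim\tau^H$, and let $P_\tau$ be the orthogonal projection onto $\tau^H$. The operator $P_\tau\tau(g)P_\tau$ depends only on the double coset of $g$. Define
\[
a_{\tau\omega}=d_\tau\,p_\omega\,\|P_\tau\tau(g)P_\tau\|_{\mathrm{HS}}^2\qquad(g\in\omega).
\]
These numbers satisfy
\begin{equation}\label{eq:three}
\sum_\omega a_{\tau\omega}=m_\tau^2,\qquad\sum_\tau a_{\tau\omega}=1,\qquad a_{\tau\omega}\leq d_\tau m_\tau p_\omega .
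\end{equation}
The first relation is Schur orthogonality for the $m_\tau^2$ matrix coefficients formed from an orthonormal basis of $\tau^H$. The second is the Plancherel formula for $1_\omega$, since $\tau(1_\omega)=p_\omega P_\tau\tau(g)P_\tau$. The third holds because $P_\tau\tau(g)P_\tau$ is a contraction of rank at most $m_\tau$.

By the first relation,
\[
\sum_\tau\frac{m_\tau^3}{d_\tau}=\sum_{\omega,\omega'}\ \sum_{\tau:\,m_\tau>0}\frac{a_{\tau\omega}\,a_{\tau\omega'}}{d_\tau m_\tau}.
\]
By the third and the second, the inner sum is at most $p_\omega\sum_\tau a_{\tau\omega'}=p_\omega$. By symmetry it is also at most $p_{\omega'}$.
\end{proof}

\subsection{Double cosets of a Borel subgroup}\label{subsec:Borel}

In this subsection $F$ is a non-Archimedean local field of any characteristic. Let $\GG$ be a split connected reductive group over $\cO$. We assume that it is not a torus, that case being trivial. Let $\BB=\underline T\,\underline N$ and $\BB^-=\underline T\,\underline N^-$ be opposite Borel subgroups, and put $K=\GG(\cO)$ and $H=\BB(\cO)$.

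As a $K$-space, $K/H$ is isomorphic to $G/B^-$. The masses of the double cosets of $H$ are therefore the masses of the $H$-orbits on $G/B^-$, for the $K$-invariant probability measure $\nu$. The big cell $NB^-/B^-\simeq N$ has full measure.

Let $V=\bigwedge^{\dim\underline N}\mathrm{Lie}(G)$, with the $K$-invariant norm given by its integral structure. Let $v\in V$ be a generator of the top exterior power of the $\cO$-module $\mathrm{Lie}(\underline N^-)$, and put
\[
\ell(u)=\|uv\|\qquad(u\in N).
\]
Normalize $du$ so that $\underline N(\cO)$ has volume $1$. By the Iwasawa decomposition, $d\nu=c_0\,\ell(u)^{-1}du$ on the big cell, for some $c_0>0$. The convergence statement in the Gindikin--Karpelevich formula (see \cite[\S3]{Cs}) reads
\begin{equation}\label{eq:GK}
\int_N\ell(u)^{-s}\,du<\infty\qquad\text{for all }s>\tfrac12 .
\end{equation}

On the big cell, $\underline N(\cO)$ acts by left translation and $\underline T(\cO)$ by conjugation, and both preserve $\ell$. The $H$-orbit of $u$ is open. It is a union of $k(u)$ cosets of $\underline N(\cO)$, where $k(u)$ is the index in $\underline T(\cO)$ of the open subgroup
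\[
T_u=\{t\in\underline T(\cO):tut^{-1}\in\underline N(\cO)u\}.
\]
So this orbit has Haar volume $k(u)$ and mass $c_0k(u)/\ell(u)$. Summing over the orbits $\omega$ in the big cell gives
\begin{equation}\label{eq:sqrt}
\sum_\omega p_\omega^{1/2}=c_0^{1/2}\int_N\ell(u)^{-1/2}\,k(u)^{-1/2}\,du .
\end{equation}

\begin{lem}\label{lem:torus}
There are $c_1,\eta>0$ such that $k(u)\geq c_1\ell(u)^\eta$ for all $u\in N$.
\end{lem}

\begin{proof}
Let $\lambda:\mathbb G_m\to\underline T$ be the sum of the positive coroots. Write $V=\bigoplus_{j=0}^JV_j$, where $\lambda(z)$ acts on $V_j$ by $z^{j_0+j}$ and $j_0$ is the lowest weight. Then $V_0=Fv$, and $u^{-1}v\in v+\bigoplus_{j\geq1}V_j$.

Let $z\in\cO^\times$, and suppose that $t=\lambda(z)$ lies in $T_u$, say $tut^{-1}=nu$. Then $utu^{-1}=n^{-1}t$ lies in $K$, so the operator $A=z^{-j_0}utu^{-1}$ on $V$ has norm $1$. We have
\[
\prod_{j=1}^J(A-z^j)\,v=u\prod_{j=1}^J(z^{-j_0}t-z^j)\,u^{-1}v=\prod_{j=1}^J(1-z^j)\cdot uv .
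\]
The left side has norm at most $1$. Hence $|\prod_{j=1}^J(1-z^j)|\leq\ell(u)^{-1}$.

Up to sign this is a monic polynomial in $z$, of degree $e=J(J+1)/2$. So $z$ is within distance $\ell(u)^{-1/e}$ of one of its roots in $\overline F$. The set of such $z$ has measure at most $e\,\ell(u)^{-1/e}$ in $\cO$. Therefore
\[
k(u)\geq[\cO^\times:\lambda^{-1}(T_u)]\geq(1-q^{-1})\,e^{-1}\,\ell(u)^{1/e}.\qedhere
\]
\end{proof}

By Lemma \ref{lem:torus} and (\ref{eq:GK}), the integral (\ref{eq:sqrt}) converges. Proposition \ref{prop:cosets} now gives
\begin{equation}\label{eq:S}
S:=\sum_{\tau\in\Irr(K)}\frac{m_\tau^3}{d_\tau}<\infty,\qquad\text{where }m_\tau=\dim\tau^{\BB(\cO)} .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:ps}]
The restriction $\pi|_K$ embeds in $\Ind_H^K\xi$ for a smooth character $\xi$ of $H$. Let $r$ be so large that $\xi$ factors through $\BB(\cO/\varpi^r)$. Let $\psi_\xi$ be the character of the representation of $\overline K=\GG(\cO/\varpi^r)$ induced from $\xi$. The formula for an induced character gives $|\psi_\xi|\leq\psi_1$ pointwise. Hence
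\[
\sum_{\tau\in\Irr(\overline K)}\frac{m(\tau,\pi)^3}{d_\tau}\leq\psi_\xi^{*3}(1)\leq\psi_1^{*3}(1)\leq S .
\]
Let $r\to\infty$.
\end{proof}

\section{Singularities of convolutions of the Grothendieck--Springer map}

\subsection{An integral over split elements}

We keep the notation of \S\ref{subsec:Borel}, with $F$ of characteristic $0$. Let $\sigma$ be the pushforward of the Haar measure of $K\times H$ under $(k,b)\mapsto kbk^{-1}$. It is a conjugation invariant probability measure, and $\int\overline{\chi_\tau}\,d\sigma=m_\tau$. Hence $\sigma^{*3}$ has Fourier series $\sum_\tau m_\tau^3d_\tau^{-2}\chi_\tau$. By (\ref{eq:S}) this series converges uniformly, and $\sigma^{*3}$ has a continuous density bounded by $S$.

The scheme $\GS=\GG\times^{\BB}\BB$ is smooth over $\cO$, and $\sigma$ is the pushforward of the canonical probability measure on $\GS(\cO)$. The schemes $\GS$ and $\GG$ have the same dimension and the same number of points over the residue field. So the density of $\sigma$ is the sum, over the fiber of $\GS(\cO)\to K$, of the inverse absolute value of the Jacobian. At $(b,\BB)$, where $b\in H$ has torus part $t$, this absolute value is
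\[
\prod_{\alpha>0}|1-\alpha(t)|=|D(b)|^{1/2},
\]
because every $\alpha(t)$ is a unit.

Let $K^{\mathrm{spl}}$ be the set of $x\in K$ which lie in a Borel $F$-subgroup and have $D(x)\neq0$. It is the image of the \'etale locus of $\GS(\cO)\to K$, so it is open. We have shown that
\[
\sigma\geq\vartheta(x)\,dx,\qquad\text{where }\vartheta=1_{K^{\mathrm{spl}}}|D|^{-1/2}.
\]

\begin{lem}\label{lem:split}
For $g\in K$, let $U_g$ be the set of $(x,y)$ such that $x$, $y$ and $y^{-1}x^{-1}g$ all lie in $K^{\mathrm{spl}}$. Then for every $g\in K$,
\[
\int_{U_g}|f_g(x,y)|^{-1/2}\,dx\,dy\leq S .
\]
\end{lem}

\begin{proof}
The integral is $\vartheta^{*3}(g)$, so it is at most $S$ for almost every $g$. The function $\vartheta$ is lower semicontinuous, and by Fatou's lemma so is $\vartheta^{*3}$. Thus $\{\vartheta^{*3}>S\}$ is an open null set, and it is empty.
\end{proof}

\subsection{The log-canonical threshold of a product of three discriminants}

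\begin{proof}[Proof of Theorem \ref{D}]
Log-canonical thresholds are unchanged by extension of the base field, and $(\GG,g)$ is defined over a finitely generated field. We may therefore assume that $k=\C$ and that $\GG$ is the base change of a split group over $\mathbb Z$. We may also assume that $\GG$ is not a torus, since otherwise $D=1$.

Let $Z=\Phi_{0,3}^{-1}(g)$. A point of $Z$ is a pair $(x,y)\in\GG^2$ together with three Borel subgroups containing $x$, $y$ and $y^{-1}x^{-1}g$ respectively. The projection $Z\to\GG^2$ is proper and surjective, and has finite fibers over $\{f_g\neq0\}$. Choose an irreducible component of $Z_{\mathrm{red}}$ which dominates $\GG^2$. By resolution of singularities we obtain a smooth irreducible variety $Y$ and a morphism
\[
\Lambda:Y\to Z\to\GG^2
\]
which is proper, surjective and generically finite, and such that
\[
\mathrm{div}(f_g\circ\Lambda)=\sum_ia_iE_i,\qquad\mathrm{div}(\Jac\Lambda)=\sum_ib_iE_i
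\]
for a simple normal crossings divisor $\sum_iE_i$. We claim that
\begin{equation}\label{eq:disc}
b_i+1>a_i/2\qquad\text{for every }i.
\end{equation}

Fix $i$, and a point $w\in E_i(\C)$ on no other $E_j$. All these data are defined over a finitely generated subfield of $\C$. By Theorem \ref{thm:Cassels}, we can embed this subfield in some $\Qp$ so that $g\in K$ and $\Lambda(w)\in K^2$, where $K=\GG(\Zp)$. A small neighborhood $W$ of $w$ in $Y(\Qp)$ is then mapped into $K^2$. Since $\Lambda$ factors through $Z$, each point of $W$ provides three Borel subgroups defined over $\Qp$. Hence $\Lambda$ maps $W\cap\{f_g\circ\Lambda\neq0\}$ into $U_g$. By the change of variables formula and Lemma \ref{lem:split},
\[
\int_W|\Jac\Lambda|\,|f_g\circ\Lambda|^{-1/2}\leq\deg(\Lambda)\,S<\infty .
\]
Near $w$ the integrand is a constant multiple of $|z|^{b_i-a_i/2}$, where $z$ is a local coordinate defining $E_i$. This proves (\ref{eq:disc}).

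There are finitely many $i$, so some $c>\frac12$ satisfies $b_i+1>ca_i$ for all of them. Then $|\Jac\Lambda|_\C\,|f_g\circ\Lambda|_\C^{-c}$ is locally integrable on $Y(\C)$. As $\Lambda$ is proper and surjective, $|f_g|_\C^{-c}$ is locally integrable on $\GG(\C)^2$. Thus $\lct(f_g)\geq c$.
\end{proof}

\subsection{Framed local systems}

\begin{proof}[Proof of Theorem \ref{E}]
We use the split model of $\GG$ over $\mathbb Z$. Let $p$ be a prime and $K=\GG(\Zp)$. Let $\mu$ be the pushforward under $\Phi_{\gamma,k}$ of the canonical probability measure on $K^{2\gamma}\times\GS(\Zp)^k$. It is the convolution of $k$ copies of $\sigma$ with $\gamma$ copies of the law of a commutator. By Frobenius' formula the latter has Fourier series $\sum_\tau d_\tau^{-1}\chi_\tau$. So $\mu$ has Fourier series
\[
\sum_\tau m_\tau^k\,d_\tau^{1-2\gamma-k}\,\chi_\tau .
\]

Suppose that $2\gamma-2+k>0$. The term indexed by $\tau$ has supremum norm $(m_\tau/d_\tau)^kd_\tau^{2-2\gamma}$. If $\gamma=0$, then $k\geq3$ and this is at most $m_\tau^3/d_\tau$. If $\gamma\geq1$, it is at most $m_\tau/d_\tau\leq m_\tau^3/d_\tau$. By (\ref{eq:S}), $\mu$ has continuous density.

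Consider a point of $\GG^{2\gamma}\times\GS^k$ over a finitely generated field. By Theorem \ref{thm:Cassels}, each finite extension of this field embeds in some $\Qp$ in such a way that the point becomes integral. Theorem \ref{thm:AA}(3) shows that $\Phi_{\gamma,k}$ is (FRS) at this point. Hence it is (FRS).

The remaining cases are $\gamma=0$ and $k\in\{1,2\}$. If $\Phi_{0,k}$ were (FRS), then $\sigma*\sigma$ would have bounded density by Theorem \ref{thm:AA}(2). Its average over an open normal subgroup $K'$ is $\sum_{\tau\in\Irr(K/K')}m_\tau^2$. These sums are unbounded, because $K/H$ is infinite.
\end{proof}

\section{Convolutions of characters and upper bounds on multiplicities}

We return to an arbitrary connected reductive group over a local field of characteristic $0$.

\begin{proof}[Proof of Theorem \ref{A}]
By restriction of scalars we may assume that $F\neq\C$. Put $u_i=\phi_i\theta_{\pi_i}$ and $\Omega=\mathrm{supp}\,\phi_1\times\mathrm{supp}\,\phi_2$. The value of the convolution at $g$ is the integral over $\Omega$ of
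\[
I_g(x,y)=u_1(x)\,u_2(y)\,u_3(y^{-1}x^{-1}g).
\]
By Theorem \ref{thm:HC}, $|I_g|\leq C|f_g|^{-1/2}$ with $C$ independent of $g$.

Fix $g_0\in G$. By Theorem \ref{D} there is a rational $c\in(\frac12,1)$ with $c<\lct(f_{g_0})$. By Lemma \ref{lem:stable}, the functions $I_g$ with $g$ near $g_0$ form a bounded subset of $L^{2c}(\Omega)$. Since $2c>1$, they are uniformly integrable. Moreover, as $g\to g_0$ we have $I_g\to I_{g_0}$ at every point where $f_{g_0}\neq0$, hence almost everywhere. Vitali's convergence theorem gives $I_g\to I_{g_0}$ in $L^1(\Omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Put $u=1_K\theta_\pi$. For an open normal subgroup $K'$ of $K$, let $e_{K'}$ be its Haar probability measure. Then $u*e_{K'}$ is the character of $K$ on $\pi^{K'}$, that is,
\[
u*e_{K'}=\sum_{\tau\in\Irr(K/K')}m(\tau,\pi)\chi_\tau .
\]
Since $e_{K'}$ is a central idempotent, for every $j\geq1$ we get
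\[
\sum_{\tau\in\Irr(K/K')}m(\tau,\pi)^j\,d_\tau^{2-j}=(u^{*j}*e_{K'})(1)\leq\|u^{*j}\|_\infty .
\]
Now let $K'$ shrink to the identity. For $j=3$ the right side is finite by Theorem \ref{A}, which proves (1). For $j=2$ and $\dim\pi=\infty$ the left side tends to infinity, because $\pi$ is admissible and so has infinitely many $K$-types. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zeta}]
The first claim follows from $m(\tau,\pi)\leq m(\tau,\pi)^3$. The Fourier transform of $u*u$ at $\tau$ is the scalar $(m(\tau,\pi)/d_\tau)^2$. The inverse Hausdorff--Young inequality gives
\[
\|u*u\|_3^{3/2}\leq\sum_\tau d_\tau^2\Big(\frac{m(\tau,\pi)}{d_\tau}\Big)^3<\infty .\qedhere
\]
\end{proof}

\section{Lower bounds on multiplicities of $K$-types in $\GL_n$}

In this section $G=\GL_n(F)$, $K=\GL_n(\cO)$, and $\BB$ is the group of \emph{lower} triangular matrices. For a parabolic subgroup $P\supseteq B$ we write $I_P$ for the normalized induction of the trivial character. Then $m(\tau,I_B)=\dim\tau^{\BB(\cO)}$.

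\subsection{The unramified principal series}

Fix $a,b\geq1$ with $n=2a+b$. Let $s$ be a positive even integer, and put $R=\cO/\varpi^s$ and $Q=q^s$. In this subsection implied constants may depend on $n$ and $F$, but not on $s$.

\begin{prop}\label{prop:lower}
For every such $s$ there is $\tau\in\Irr(K)$ with
\[
\dim\tau^{\BB(\cO)}\gg Q^{(a-1)(b-1)+\binom a2}\qquad\text{and}\qquad d_\tau\ll Q^{3a^2+3ab+\binom a2+\binom b2}.
\]
\end{prop}

\begin{proof}
We write matrices in blocks of sizes $(a,b,a)$.

\emph{Step 1: reduction to a finite parabolic group.}
Let $\delta=\mathrm{diag}(\varpi^s1_a,1_b,\varpi^{-s}1_a)$ and $\Gamma=K\cap\delta K\delta^{-1}$. An element of $K$ lies in $\Gamma$ when its $(i,j)$ block is divisible by $\varpi^{s(j-i)}$ for all $i<j$. Hence $\Gamma\supseteq\BB(\cO)$ and $[K:\Gamma]\ll Q^{2ab+2a^2}$. The homomorphism $g\mapsto\delta^{-1}g\delta\bmod\varpi^s$ maps $\Gamma$ onto
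\[
\mathsf P=\left\{\begin{pmatrix}g_1&X&Z\\0&g_2&Y\\0&0&g_3\end{pmatrix}\right\}\leq\GL_n(R).
\]
It maps $\BB(\cO)$ onto the group $\mathsf C$ of block diagonal matrices with lower triangular blocks.

Let $\rho\in\Irr(\mathsf P)$, inflate it to $\Gamma$, and let $\tau$ be an irreducible constituent of $\Ind_\Gamma^K\rho$. Then $\tau|_\Gamma$ contains $\rho$, so
\[
\dim\tau^{\BB(\cO)}\geq\dim\rho^{\mathsf C}\qquad\text{and}\qquad d_\tau\ll Q^{2ab+2a^2}\dim\rho .
\]
It therefore suffices to find a representation $\Sigma$ of $\mathsf P$, of length $O(1)$, such that
\begin{equation}\label{eq:Sigma}
\dim\Sigma\ll Q^{a^2+ab+\binom a2+\binom b2}\qquad\text{and}\qquad\dim\Sigma^{\mathsf C}\gg Q^{(a-1)(b-1)+\binom a2}.
\end{equation}

\emph{Step 2: a principal series of bounded length.}
Let $\psi$ be an additive character of $R$ which is non-trivial on $\varpi^{s-1}R$. Fix distinct $\xi_1,\dots,\xi_{a+b}\in\cO$ with sum $0$, independently of $s$. Choose characters $\chi_1,\dots,\chi_{a+b}$ of $R^\times$ with trivial product, such that
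\[
\chi_i(1+\varpi^{s/2}w)=\psi(\varpi^{s/2}\xi_iw)\qquad(w\in R).
\]
Let $\mathsf M=\GL_a(R)\times\GL_b(R)$, and let $\mathsf B^+=\mathsf B_a^+\times\mathsf B_b^+$ be its subgroup of upper triangular matrices. The $\chi_i$ define a character $\chi$ of $\mathsf B^+$. Put $\Pi=\Ind_{\mathsf B^+}^{\mathsf M}\chi$, so that $\dim\Pi\ll Q^{\binom a2+\binom b2}$. We claim that $\Pi$ has length $O(1)$.

The kernel of reduction modulo $\varpi^{s/2}$ is an abelian normal subgroup of $\mathsf M$. Its characters are $1+\varpi^{s/2}w\mapsto\psi(\varpi^{s/2}\tr(\Xi w))$, where $\Xi\in(M_a\times M_b)(\cO/\varpi^{s/2})$. By Mackey's formula, each $\Xi$ occurring in $\Pi$ is conjugate to an upper triangular one with diagonal $(\xi_i)$. For such a $\Xi$, restrict $w\mapsto[\Xi,w]$ to matrices with zero diagonal, and discard the diagonal of the result. This map is triangular in a suitable order of the matrix entries, and its diagonal entries are differences $\xi_i-\xi_j$ with $i\neq j$. So its kernel has size $O(1)$.

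It follows that the centralizer of $\Xi$ has $O(Q^{(a+b)/2})$ elements, and that its $\mathsf M$-orbit has $\gg Q^{\binom a2+\binom b2}$ elements. By Clifford's theorem, this is a lower bound for the dimension of each irreducible constituent of $\Pi$. The claim follows.

\emph{Step 3: the representation $\Sigma$.}
We have $\mathsf P=\mathsf A\rtimes\mathsf L$, where $\mathsf A=\{g_1=g_2=g_3=1,\ Y=0\}$ is abelian and $\mathsf L=\{X=Z=0\}$. Let $\eta(X,Z)=\psi(\tr Z)$, a character of $\mathsf A$. Conjugation by $(g_1,g_2,g_3,Y)\in\mathsf L$ replaces $Z$ by $g_1(Z-Xg_2^{-1}Y)g_3^{-1}$. Hence the stabilizer of $\eta$ in $\mathsf L$ is $\{g_1=g_3,\ Y=0\}$, which we identify with $\mathsf M$. Put
\[
\Sigma=\Ind_{\mathsf A\rtimes\mathsf M}^{\mathsf P}(\eta\otimes\Pi).
\]
By Mackey's little group method, $\Sigma$ has the same length as $\Pi$. Since $[\mathsf L:\mathsf M]\leq Q^{a^2+ab}$, the first estimate in (\ref{eq:Sigma}) holds.

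\emph{Step 4: counting fixed vectors.}
We have $\mathsf C\leq\mathsf L$ and $\Sigma|_{\mathsf L}=\Ind_{\mathsf B^+}^{\mathsf L}\chi$, and $\chi$ is trivial on the scalar matrices. So $\dim\Sigma^{\mathsf C}$ is at least the number of $\mathsf C$-orbits on $\mathsf L/\mathsf B^+$ whose stabilizers consist of scalars. The points of $\mathsf L/\mathsf B^+$ are parametrized by
\[
(\varphi,\,y,\,\mathcal F,\,\mathcal F')=(g_1g_3^{-1},\ Yg_3^{-1},\ g_3\mathsf B_a^+,\ g_2\mathsf B_b^+),
\]
and $(c_1,c_2,c_3)\in\mathsf C$ sends this point to $(c_1\varphi c_3^{-1},\,c_2yc_3^{-1},\,c_3\mathcal F,\,c_2\mathcal F')$.

Consider the points for which $\varphi$ is the antidiagonal permutation matrix, $\mathcal F'=\mathsf B_b^+$, and all entries of $y$ are units. The flag $\mathcal F$ is arbitrary, so there are at least $(\#R^\times)^{ab}Q^{\binom a2}$ of them. Suppose that $(c_1,c_2,c_3)$ carries one such point to another. Then $c_1=\varphi c_3\varphi^{-1}$ and $c_2\in\mathsf B_b^+$, so all the $c_i$ are diagonal. If it also fixes $y$, then it is a scalar matrix. Thus these points have scalar stabilizers, and an orbit contains at most $(\#R^\times)^{a+b-1}$ of them. This gives the second estimate in (\ref{eq:Sigma}).
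\end{proof}

\subsection{Generic representations}

\begin{lem}\label{lem:generic}
If $\pi$ is an irreducible generic representation of $G$, then $\kappa(\pi)=\kappa(I_B)$.
\end{lem}

\begin{proof}
By the local character expansion (\cite{How74}, \cite[Theorem 16.2]{HC99}), near the identity
\begin{equation}\label{eq:lce}
\theta_\pi=\sum_{P\supseteq B}c_P\,\theta_{I_P}
\end{equation}
for some constants $c_P$, and $\theta_{I_P}(\exp\varpi A)=q^{\dim G/P}\theta_{I_P}(\exp A)$ for small $A$. As $\pi$ is generic, $c_B\neq0$ \cite{Rod}.

Fix a non-trivial additive character $\psi$ of $F$. For large $j$ let $K_j=\exp(\varpi^jM_n(\cO))$, and for $X\in M_n(F)$ put
\[
\beta_j(P,X)=\int_{M_n(\cO)}\theta_{I_P}(\exp\varpi^jA)\,\psi(-\tr XA)\,dA .
\]
Kirillov's character formula for $K_j$ \cite{How77} gives a surjection $X\mapsto\tau_X$ from $M_n(F)$ to $\Irr(K_j)$ such that $m(\tau_X,I_P)=d_{\tau_X}\beta_j(P,X)$ for every $P$.

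Fix a large $j_0$. Since $I_P|_K$ embeds in $I_B|_K$, we have $0\leq\beta_{j_0}(P,X)\leq\beta_{j_0}(B,X)$ for all $X$. By homogeneity, $\beta_j(P,X)=q^{(j-j_0)\dim G/P}\beta_{j_0}(P,X)$ for $j\geq j_0$. Therefore, for $P\neq B$,
\[
m(\tau,I_P)\leq q^{j_0-j}\,m(\tau,I_B)\qquad\text{for all }\tau\in\Irr(K_j).
\]
If $j$ is large enough, (\ref{eq:lce}) now gives
\[
\tfrac12|c_B|\,m(\tau,I_B)\leq m(\tau,\pi)\leq2|c_B|\,m(\tau,I_B)\qquad\text{for all }\tau\in\Irr(K_j).
\]
We conclude by Lemma \ref{lem:indep}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Letting $s\to\infty$ in Proposition \ref{prop:lower} proves (\ref{eq:lower}) for $I_B$, and Lemma \ref{lem:generic} transfers it to $\pi$. For $n\geq5$, the choice $a=2$ makes the bound positive.

Now choose $a,b$ with $b/a=t+O(1/n)$, for a fixed $t>0$. The right side of (\ref{eq:lower}) is then
\[
\frac{2t+1}{t^2+6t+7}+O\Big(\frac1n\Big).
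\]
The main term is largest at $t=(\sqrt{17}-1)/2$, where it equals $(5-\sqrt{17})/4$. The upper bound is Theorem \ref{B}.
\end{proof}

\end{document}
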